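# Solving Extensive-Form Games Takes Polynomially Many Tree Traversals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counterfactual regret minimization (CFR) and first-order methods solve a zero-sum extensive-form game by repeated gradient computations, each of which traverses the game tree. Their dependence on the number of iterations has improved steadily, but the constants in their guarantees can be polynomial in the size of the tree. For matrix games the constant is logarithmic. We prove that this gap is unavoidable. On binary game trees with $N$ leaves and depth $O(\log N)$, every randomized algorithm needs $N^{\Omega(1)}$ rounds of exact gradient queries to reach any nontrivial constant accuracy. The same games show that the $O(\log|\mathcal V|/T)$ rate of optimistic multiplicative weights, where $\mathcal V$ is the set of reduced pure strategies, has a nearly optimal constant. We also show that estimating the value to accuracy $N^{-o(1)}$ requires reading $N^{1-o(1)}$ leaves, even with quantum queries.

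## 1 Introduction

CFR (Zinkevich et al., 2007) and its descendants are the standard tools for large zero-sum *extensive-form games* (EFGs). Their guarantees have the form $C/T^{p}$, where $T$ counts traversals of the game tree and $C$ depends on the tree. Farina, Kroer, Brown and Sandholm (2019) raised $p$ from $1/2$ to $3/4$ within CFR. Their stability parameters shrink geometrically with depth, and they found the resulting stepsizes too conservative in their larger games. Later CFR variants attain $p=1$ up to a logarithm (Farina et al., 2023), or under a full-support assumption (Zhang et al., 2025).

The constant $C$ has been more stubborn. Optimistic multiplicative weights on the reduced pure strategies $\mathcal V$ converges at rate $O(\log|\mathcal V|/T)$ (Rakhlin and Sridharan, 2013; Syrgkanis et al., 2015), and each iteration can be carried out with one gradient computation (Farina et al., 2022). In a matrix game with $N$ entries, $\log|\mathcal V|\le\log N$. In an EFG with $N$ leaves, $\log|\mathcal V|$ can be a power of $N$. Could a better regularizer, predictor or decomposition make the number of traversals polylogarithmic in $N$?

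In this paper we show that it cannot. For payoffs in $[-1,1]$, every pair of strategies has saddle-point residual at most $2$. We prove that reaching residual $2-\delta$, for any fixed $\delta>0$, takes more than $N^{1/700}$ rounds of gradient queries. The algorithm may be randomized, may compute without limit, and may ask polynomially many queries per round. It follows that any guarantee $C/T^p$ must have $C=N^{\Omega(p)}$. In terms of pure strategies the bound is nearly tight: $(\log|\mathcal V|)^{1-\delta}$ queries are needed on games whose size is polynomial in $\log|\mathcal V|$.

Earlier lower bounds address different questions. Fan et al. (2024) and Soleymani et al. (2026) show that $\sqrt{T\log|\mathcal V|}$ is the right regret against an adversary. This does not constrain an algorithm that controls both players. Hadiji et al. (2023), Kornowski and Shamir (2026), and Wu and Fang (2026) bound the gradient complexity of matrix games in terms of the accuracy $\epsilon$. The right order there is $\epsilon^{-2/3}$ up to logarithms (Karmarkar et al., 2026), and no matrix game is hard at constant accuracy. Anagnostides et al. (2023) obtain conditional lower bounds for general-sum EFGs. We know of no previous superlogarithmic lower bound for zero-sum EFGs at constant accuracy.

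Our games let two players settle the outcome of a long chain of table lookups by bisection. Bisection is a classical device in refereed games (Feige and Kilian, 1997; Canetti et al., 2013). Such a game is not yet hard, because its payoff matrix is so structured that a few gradients reveal the tables. The main new idea is a *decoy mode*. With small probability, and without telling the players, chance replaces the referee's announcements by coin flips and the payoffs by Gaussian noise. The value barely moves, but a gradient becomes only a noisy, diluted lookup. We then show that limited guessing cannot shorten the chain by much. The analysis uses Gaussian conditioning (Simchowitz et al., 2018; Wu and Fang, 2026) and a hybrid argument in the spirit of Bennett et al. (1997).

Sampling variants of CFR read individual leaves, so they fall outside the gradient model. Section 6 gives a separate, nearly linear lower bound for leaf queries. It also shows that the quadratic quantum speedup for perfect-information trees does not survive hidden information.

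**Notation.** Logarithms are to base $2$, $H$ is the binary entropy, and $\|\cdot\|$ is the Euclidean norm. We write $\mathbf 1[\cdot]$ for an indicator and $a_C$ for the restriction of a tuple $a$ to the positions in $C$.

## 2 Sequence Form and Gradient Access

We consider perfect-recall games between two players, Max and Min, in which each leaf pays Max an amount in $[-1,1]$. In sequence form (von Stengel, 1996) the value is
$$\max_{x\in\mathcal X}\min_{y\in\mathcal Y}x^\top Ay .$$
The rows and columns of $A$ are indexed by the two players' action sequences. An entry is the sum of chance probability times payoff over the leaves that have those two sequences. The *residual* of a pair of strategies is
$$\xi(x,y)=\max_{x'\in\mathcal X}x'^\top Ay-\min_{y'\in\mathcal Y}x^\top Ay' .$$

**Definition 1 (First-order algorithm).** A first-order algorithm knows the tree, the information sets and the chance probabilities, but not the payoffs. In each *round* it submits a batch of *gradient queries*. A query is an arbitrary pair of real vectors $(x,y)$, and its answer is the exact pair $(Ay,A^\top x)$. The algorithm may be randomized. An $R$-round algorithm stops after $R$ rounds whatever the answers are.

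Counterfactual losses and best responses can be computed from a gradient and the player's own strategy. Definition 1 therefore covers CFR with any local regret minimizers, predictions, discounting, alternation and averaging. It also covers mirror prox, the excessive gap technique, and methods that build a model of $A$ from past answers.

## 3 A Family of Hard Games

### 3.1 Choice of Parameters

Fix $\gamma\in(0,1/10]$. Let $\Sigma$ be an alphabet of size $B=2^{\lceil14/\gamma\rceil}$, split into equal halves $\Sigma^+$ and $\Sigma^-$. The games are indexed by an integer $k$, and asymptotic notation refers to $k\to\infty$ with $\gamma$ fixed. Set
$$s=\lfloor\gamma k\rfloor,\qquad R=\big\lceil2^{(1-\gamma-H(\gamma))k}\big\rceil-1,$$
$$\pi=\frac1k,\qquad \nu=\frac{2^{-k/2}}{k},\qquad \sigma=\pi2^{-k}\nu=\frac{2^{-3k/2}}{k^2},\qquad\theta=2^{-9k}.$$

### 3.2 A Chain of Lookups

Call a binary string a *node* if its length is less than $k$, and a *cell* if its length is $k$. We view strings as paths in a binary tree, where $1$ is a right turn. The nodes at which $z$ turns right form the set
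$$P(z)=\{z_1\cdots z_{i-1}: z_i=1\}.$$

For a cell $t\ne1^k$, let $j(t)$ be the position of its last zero, and let $v(t)=t_1\cdots t_{j(t)-1}$. For $t=1^k$, let $j(t)=0$ and $v(t)=\star$, a new symbol. Then $v$ is a bijection from the cells to the nodes together with $\star$. Every node in $P(t)$ is the image of a cell that precedes $t$ lexicographically.

Each cell has a *table* $f_t:\Sigma^{P(t)}\to\Sigma$. All table entries are independent and uniform. The tables determine *labels*, computed in the lexicographic order of the cells:
$$\lambda_{v(t)}=f_t\big(\lambda_{P(t)}\big).\tag{1}$$
We call $\lambda_{P(t)}$ the *address* of $t$.

For example, let $k=2$ and write $\varnothing$ for the empty string. The chain is
$$\lambda_0=f_{00}(),\qquad\lambda_\varnothing=f_{01}(\lambda_0),\qquad\lambda_1=f_{10}(\lambda_\varnothing),\qquad\lambda_\star=f_{11}(\lambda_\varnothing,\lambda_1).$$

### 3.3 The Game

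For a cell $t$, write
$$j=j(t),\qquad U=\{i\ge1:t_i=1\},\qquad D=\{i\ge1:t_i=0\}\setminus\{j\}.$$
We identify $U$ with $P(t)$ through $i\mapsto t_1\cdots t_{i-1}$. For $I\subseteq D$, put $C(I)=U\cup I\cup\{j\}$. The game proceeds as follows.

1. Chance selects the *real mode* with probability $1-\pi$ and the *decoy mode* with probability $\pi$. Neither player is told the mode.
2. Max privately chooses $a_0\in\Sigma^+$, and Min privately chooses $b_0\in\Sigma^-$.
3. For $i=1,\dots,k$, Max and Min privately choose $a_i,b_i\in\Sigma$, and then a bit $t_i$ is announced. In the real mode, $t_i=\mathbf 1[a_i=b_i]$. In the decoy mode, $t_i$ is a fair coin.
4. Let $t$ be the announced cell. In the real mode, Max receives
$$\psi_t(a,b)=\mathbf 1[a_j=f_t(a_U)]-\mathbf 1[b_j=f_t(a_U)].$$
In the decoy mode, Max receives
$$Z_t(a,b)=\nu\sum_{I\subseteq D}G_{t,I}\big[a_{C(I)},b_{C(I)}\big].$$

Here $G_{t,I}$ is a matrix with rows indexed by $a_{C(I)}$ and columns by $b_{C(I)}$. All entries of these matrices are independent standard Gaussians, independent of $f$.

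The game has perfect recall, and only its payoffs are random. It has $N=(2^k+1)B^{2k+2}/4$ leaves, and each player has $|\mathcal V|=B^{2^k}/2$ reduced pure strategies. If symbols are entered one bit at a time, the tree is binary and has depth $O(\log N)$. This adds only zero rows and columns to $A$.

**Lemma 1.** *With probability $1-o(1)$, all payoffs lie in $[-1,1]$. In that case the value is at least $1-2/k$ if $\lambda_\star\in\Sigma^+$, and at most $-1+2/k$ if $\lambda_\star\in\Sigma^-$.*

*Proof.* Each $Z_t(a,b)$ is a centered Gaussian with variance at most $2^k\nu^2=k^{-2}$. So some payoff leaves $[-1,1]$ with probability at most $2Ne^{-k^2/2}=o(1)$.

Suppose $\lambda_\star\in\Sigma^+$. Let Max play $a_0=\lambda_\star$ and $a_i=\lambda_{t_1\cdots t_{i-1}}$. Consider the real mode. The tuple $a_U$ is the address of $t$, so (1) gives $f_t(a_U)=\lambda_{v(t)}=a_j$. Also $b_j\ne a_j$, because either $t_j=0$, or $j=0$ and the two halves are disjoint. Thus Max receives $1$. In the decoy mode he receives at least $-1$, so the value is at least $1-2\pi$.

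If $\lambda_\star\in\Sigma^-$, let Min play the labels in the same way. In the real mode $a_U=b_U$ is the address of $t$, and $f_t(a_U)=b_j\neq a_j$. Thus Max receives $-1$, and the value is at most $-1+2\pi$. ∎

## 4 Gradient Queries as Noisy Lookups

We now decompose $A$ into simple pieces, each covered by its own noise. Let $S_{t,I}$ be the matrix of the same shape as $G_{t,I}$ with entries
$$S_{t,I}\big[a_{C(I)},b_{C(I)}\big]=(1-\pi)(-1)^{|I|}\,\mathbf 1[a_{U\cup I}=b_{U\cup I}]\,\psi_t(a,b).$$
This is well defined because $\psi_t$ depends only on $a_U$, $a_j$ and $b_j$. Let $M_{t,I}=S_{t,I}+\sigma G_{t,I}$.

**Lemma 2.** *There are matrices $L_{t,I}$ and $L'_{t,I}$, independent of the payoffs, such that*
$$A=\sum_t\sum_{I\subseteq D}L_{t,I}^\top M_{t,I}L'_{t,I}.$$

*Proof.* Fix $t$, $a$ and $b$. Since $\psi_t(a,b)=0$ when $a_j=b_j$, the chance-weighted payoff of $(t,a,b)$, summed over both modes, is
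$$(1-\pi)\,\mathbf 1[a_U=b_U]\prod_{i\in D}\big(1-\mathbf 1[a_i=b_i]\big)\,\psi_t(a,b)+\pi2^{-k}Z_t(a,b).$$
Expanding the product shows that this equals $\sum_{I\subseteq D}M_{t,I}[a_{C(I)},b_{C(I)}]$.

Let $x(t,a)$ be the entry of $x$ at Max's sequence for $(t,a)$. Define $L_{t,I}x$ by summing $x(t,a)$ over all $a$ with a given restriction $a_{C(I)}$. Define $L'_{t,I}$ in the same way for Min. Then $x^\top Ay=\sum_{t,I}(L_{t,I}x)^\top M_{t,I}(L'_{t,I}y)$ for all $x$ and $y$. ∎

A gradient query can thus be answered with one left and one right product for each $M_{t,I}$. These products can in turn be replaced by queries to a simpler oracle. A *noisy lookup at cell $t$* specifies a set $I$, a side and a unit vector $u$. It returns $S_{t,I}u+\sigma g$ or $S_{t,I}^\top u+\sigma g$, where $g$ is a fresh standard Gaussian vector.

**Lemma 3.** *Consider a first-order algorithm with at most $2^k$ queries per round. There is an algorithm with the same number of rounds, and at most $2\cdot4^k$ noisy lookups per cell in each round, whose output has the same distribution for every fixed $f$.*

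The proof is a standard Gaussian conditioning argument, given in the appendix.

For a lookup vector $u$ at cell $t$ and $\alpha\in\Sigma^{P(t)}$, let $u[\alpha]$ consist of the coordinates of $u$ whose $U$-part is $\alpha$. Then $\sum_\alpha\|u[\alpha]\|^2=1$.

**Lemma 4.** *Changing the single entry $f_t(\alpha)$ moves the mean answer to a lookup $u$ at cell $t$ by at most $2B\|u[\alpha]\|$ in norm. It does not affect lookups at other cells.*

*Proof.* The matrix $S_{t,I}$ depends only on $f_t$. It is block diagonal, with blocks indexed by $a_{U\cup I}$. Each block has at most $B$ rows and columns and has entries in $[-1,1]$. Only the blocks with $a_U=\alpha$ change, each by a matrix of operator norm at most $2B$. ∎

## 5 The Lower Bound

To learn about $f_t(\alpha)$, the algorithm must put weight on $\alpha$. It can spread its weight over enough addresses to guess a few unknown labels. We first analyze an idealized process in which $s$ labels can be guessed for free. We then show that no algorithm outruns this process.

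### 5.1 An Idealized Schedule

Let $K_0=\emptyset$. For $r\ge1$, call a cell $t$ *open in round $r$* if $|P(t)\setminus K_{r-1}|\le s$, and *closed* otherwise. Set
$$K_r=\{v(t):t\text{ is open in round }r\}.$$
The schedule is deterministic. By induction on $r$, the sets $K_r$ increase and an open cell stays open. By induction along the lexicographic order, every cell eventually opens.

**Lemma 5.** *The cell $1^k$ is closed in rounds $1,\dots,R$.*

*Proof.* For a string $z$ of length at most $k$, let $\tau(z)$ be the first round in which the cell $z1\cdots1$ is open. Then $\tau(z1)=\tau(z)$, and a node $z$ belongs to $K_r$ exactly when $\tau(z0)\le r$. Put
$$d(z)=|P(z)\setminus K_{\tau(z)-1}|.$$
Define sets of cells recursively. For a cell $t$, let $\mathcal C(t)=\{t\}$. For a node $z$, let
$$\mathcal C(z)=\begin{cases}\mathcal C(z0)\cup\mathcal C(z1)&\text{if }\tau(z0)<\tau(z),\\ \mathcal C(z1)&\text{otherwise.}\end{cases}$$
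By induction, every $t\in\mathcal C(z)$ satisfies $\tau(t)\le\tau(z)$.

We claim that $|\mathcal C(z)|\ge2^{k-|z|-s+d(z)}$. For a cell, this holds because $d(t)\le s$. For a node, there are two cases.

- If $\tau(z0)<\tau(z)$, then $z\in K_{\tau(z)-1}$, so $d(z1)=d(z)$. Moreover $d(z0)\ge d(z)$, since $P(z0)=P(z)$ and the sets $K_r$ increase. Each child therefore supplies half of the claimed bound.
- Otherwise $z\notin K_{\tau(z)-1}$, so $d(z1)=d(z)+1$. The right child alone supplies the claimed bound.

At the root, the claim gives $|\mathcal C(\varnothing)|\ge2^{k-s}$.

Next, fix $r$ and consider a cell $t\in\mathcal C(\varnothing)$ with $\tau(t)=r$. If $t$ turns left at a node $z$, then $t\in\mathcal C(z0)$. Hence $r\le\tau(z0)$, and so $z\notin K_{r-1}$. Thus $t$ turns right at every node of $K_{r-1}$ on its path. Since $t$ is open in round $r$, it turns right at no more than $s$ other nodes.

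The depths of these other right turns determine $t$, by reconstructing its path from the root. So the number of such cells is at most $\sum_{i\le s}\binom ki\le2^{H(\gamma)k}$. Summing over $r\le\tau(\varnothing)$ gives
$$2^{k-s}\le\tau(\varnothing)\,2^{H(\gamma)k}.$$
Therefore $\tau(\varnothing)\ge2^{(1-\gamma-H(\gamma))k}>R$. ∎

### 5.2 Resampling Unknown Labels

Let $J$ be a set of nodes, possibly including $\star$. Draw $\varphi\in\Sigma^J$ uniformly and independently of $f$. Form tables $f^J$ from $f$ by replacing the entry $f_t(\lambda_{P(t)})$ with $\varphi_{v(t)}$, for each cell $t$ with $v(t)\in J$. Throughout, $\lambda$ denotes the labels of the original tables $f$.

**Lemma 6.** *The tuple $\lambda_J$ is uniform on $\Sigma^J$ and independent of $f^J$.*

*Proof.* The map $(f,\varphi)\mapsto(f^J,\lambda_J)$ sends a finite set to itself, and its input is uniform. It suffices to show that it is injective.

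Given $(f^J,\lambda_J)$, we can recover all labels in order. Those in $J$ are given, and the others follow from (1) because their tables were not changed. The labels locate the replaced entries. Those entries reveal $\varphi$, and overwriting them with $\lambda_J$ restores $f$. ∎

Fix a deterministic $R$-round algorithm that makes at most $2\cdot4^k$ noisy lookups per cell per round. Let
$$w_{r,t}=\sum_u\big\|u[\lambda_{P(t)}]\big\|^2,$$
where the sum is over its lookups at cell $t$ in round $r$. This quantity is determined by $f$ and the answers before round $r$. Call round $r$ *lucky* if $w_{r,t}>\theta$ for some cell $t$ that is closed in round $r$.

Let $\Pr$ refer to the experiment in which lookups are answered using $f$. Let $\Pr_J$ refer to the experiment in which they are answered using $f^J$. In both, weights and lucky rounds are defined using $\lambda$. Put
$$\Delta=\frac{B\sqrt{kR\theta}}{\sigma}\le Bk^{5/2}2^{-5k/2}.$$

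**Lemma 7.** *Let $0\le r\le R$, and let $J$ be disjoint from $K_r$ with $|J|\le k$. For every event $\mathcal E$ determined by $f$ and the answers in rounds $1,\dots,r$,*
$$\Pr[\mathcal E\text{ and no round}\le r\text{ is lucky}]\le\Pr\nolimits_J[\mathcal E]+\Delta .$$

*Proof.* Condition on $f$ and $\varphi$. In both experiments, replace all answers from the first lucky round onward by blanks. This does not change the probability of the event "$\mathcal E$ and no round $\le r$ is lucky" in either experiment.

The tables $f$ and $f^J$ differ only at the addresses of the at most $k$ cells $t$ with $v(t)\in J$. These cells are closed in rounds $1,\dots,r$. Consider a round $r'\le r$ that precedes every lucky round. Given the earlier answers, its answers are Gaussian with covariance $\sigma^2$ times the identity in both experiments. By Lemma 4, their relative entropy, in nats, is at most
$$\sum_{t:\,v(t)\in J}\frac{4B^2w_{r',t}}{2\sigma^2}\le\frac{2kB^2\theta}{\sigma^2}.$$
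Blank rounds contribute nothing. By the chain rule, the two modified transcripts have relative entropy at most $2\Delta^2$. By Pinsker's inequality, their total variation distance is at most $\Delta$. Averaging over $f$ and $\varphi$ proves the claim. ∎

### 5.3 Proof of Hardness

**Lemma 8.** *The probability that some round $r\le R$ is lucky is $o(1)$.*

*Proof.* Fix $r\le R$ and a cell $t$ that is closed in round $r$. Choose $J\subseteq P(t)\setminus K_{r-1}$ with $|J|=s+1$.

Under $\Pr_J$, the lookups of round $r$ are functions of $f^J$ and the noise. By Lemma 6 they are independent of $\lambda_J$. Conditionally on these lookups, any fixed $\alpha$ therefore equals the address $\lambda_{P(t)}$ with probability at most $B^{-(s+1)}\le2^{-14k}$. Hence
$$\mathbb E_J[w_{r,t}]\le2\cdot4^k\cdot2^{-14k}.$$
Markov's inequality gives $\Pr_J[w_{r,t}>\theta]\le2\cdot2^{-3k}$.

The event $w_{r,t}>\theta$ is determined by $f$ and the answers in the first $r-1$ rounds. Lemma 7 yields
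$$\Pr[w_{r,t}>\theta\text{ and no earlier round is lucky}]\le2\cdot2^{-3k}+\Delta .$$
If some round is lucky, then the first lucky round gives one of these events. There are at most $R\,2^k\le4^k$ pairs $(r,t)$, so the total probability is at most $2\cdot2^{-k}+Bk^{5/2}2^{-k/2}=o(1)$. ∎

We can now assemble the main result.

**Theorem 1.** *Draw the game of Section 3 conditioned on all payoffs lying in $[-1,1]$. Consider first-order algorithms with at most $2^k$ queries per round.*

1. *An $R$-round algorithm guesses the sign of the value with probability at most $1/2+o(1)$.*
2. *An $(R-1)$-round algorithm outputs strategies with residual below $2-4/k$ with probability at most $1/2+o(1)$.*

*The $o(1)$ terms do not depend on the algorithm.*

*Proof.* By Lemma 1, removing the conditioning changes probabilities by $o(1)$, and the task in part 1 becomes that of guessing which half of $\Sigma$ contains $\lambda_\star$. By Lemma 3, we may assume that the algorithm makes noisy lookups. By averaging over its coins, we may assume that it is deterministic.

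Take $J=\{\star\}$, which is disjoint from $K_R$ by Lemma 5. Under $\Pr_J$, the guess is independent of $\lambda_\star$ by Lemma 6, so it is correct with probability $1/2$. By Lemmas 7 and 8, it is correct under $\Pr$ with probability at most $1/2+\Delta+o(1)$. This proves part 1.

For part 2, let $(x,y)$ be the output. One more query determines $\ell=\min_{y'}x^\top Ay'$ and $h=\max_{x'}x'^\top Ay$. The value lies in $[\ell,h]$ and has absolute value at least $1-2/k$. If $h-\ell<2-4/k$, then $h+\ell$ has the same sign as the value. Part 1 now applies. ∎

**Corollary 1 (Size of the tree).** *Fix $\delta>0$. For all large $N$, there is a binary game tree with at most $N$ leaves and depth $O(\log N)$ with the following property. No first-order algorithm with $N^{1/700}$ rounds of $N^{1/700}$ queries each can reach residual $2-\delta$ with probability $2/3$ for all payoffs in $[-1,1]$.*

*Proof.* Take $\gamma=1/10$. Then $B=2^{140}$ and the game has $2^{281k+O(1)}$ leaves. Since $1-\gamma-H(\gamma)>0.43$, we have $R-1\ge2^{0.43k}$ for large $k$. Choose the largest $k$ that fits within $N$ leaves, and note that $0.43/281>1/700$. ∎

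**Corollary 2 (Number of pure strategies).** *For every $\delta>0$, there are arbitrarily large game trees, with $(\log|\mathcal V|)^{O(1)}$ leaves, on which reaching residual $2-\delta$ with probability $2/3$ requires $(\log|\mathcal V|)^{1-\delta}$ gradient queries.*

*Proof.* Choose $\gamma$ with $\gamma+H(\gamma)<\delta$. We have $\log|\mathcal V|=\Theta(2^k)$ and $N=2^{O(k)}$. Apply Theorem 1. ∎

Optimistic multiplicative weights reaches any constant residual with $O(\log|\mathcal V|)$ queries. The exponent of $\log|\mathcal V|$ in its guarantee therefore cannot be lowered.

**Corollary 3 (Rates and regret).** *On the games of Theorem 1, any algorithm with one gradient query per iteration has expected residual at least $1-o(1)$ after $T\le R-1$ iterations. A guarantee $\mathbb E\,\xi\le C/T^p$, valid for all $T$, thus requires $C=N^{\Omega(p)}$. Likewise, the regrets of any two regret minimizers in self-play sum to at least $(1-o(1))T$ in expectation for every $T\le R-1$.*

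*Proof.* Part 2 of Theorem 1 gives $\mathbb E\,\xi\ge(1/2-o(1))(2-4/k)$. For the second claim, take $T=R-1=N^{\Omega(1)}$. For the third, the sum of the regrets equals $T$ times the residual of the average strategies. ∎

## 6 Reading Individual Leaves

A *leaf query* returns the payoff of one chosen leaf. A quantum algorithm may make such queries in superposition. Two special cases admit sublinear algorithms. An $n\times n$ matrix game, for which $N=n^2$, can be solved with $\tilde O(n/\epsilon^2)$ randomized queries (Grigoriadis and Khachiyan, 1995). A win–lose perfect-information tree without chance can be evaluated with $N^{1/2+o(1)}$ quantum queries (Ambainis et al., 2010). Neither saving extends to general EFGs.

**Theorem 2.** *For infinitely many $N$, there is a game tree with $N$ leaves in which each player moves at most once and has $N^{o(1)}$ actions, with the following property. Estimating the value to within some $\epsilon=N^{-o(1)}$, with probability $2/3$, requires $N^{1-o(1)}$ leaf queries, classical or quantum.*

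*Proof.* The notation in this proof is local. We combine recursive secret sharing (Shamir, 1979) with a game that tests the shares for local consistency.

*The shares.* Let $q\ge4$ be a power of two, and let $m=q\log q$. Take a tree of depth $m$ in which each internal vertex $v$ has a child $vi$ for every nonzero $i\in\mathbb F_q$. The root holds a secret $\mu_{\rm root}\in\{0,1\}$. Each internal vertex $v$ draws a uniform polynomial $p_v$ of degree less than $q/2$ with $p_v(0)=\mu_v$, and sets $\mu_{vi}=p_v(i)$. The values at depth $m$ are the *shares*.

Any set of fewer than $(q/2)^m$ shares has a joint law that does not depend on the value at the root. We prove this by induction on the depth, for arbitrary root values in $\mathbb F_q$. At most $q/2-1$ child subtrees contain $(q/2)^{m-1}$ or more of the chosen shares. The values at those children are uniform whatever the root value is. By induction, the chosen shares in each other subtree have a law that does not depend on the value at that subtree's root.

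*The game.* Chance picks a level $j\in\{1,\dots,m\}$ with probability $2^j/(2^{m+1}-2)$, a uniform vertex $w=vi$ at that level, and a hidden fair coin. Min is told $w$ and privately chooses $c\in\mathbb F_q$. Max, when he moves, is told only the name of one vertex. He chooses a polynomial $p$ of degree less than $q/2$, and must have $p(0)=0$ if that vertex is the root.

- On heads, Max is told $v$ and receives $\mathbf 1[p(i)=c]$.
- On tails with $j<m$, Max is told $w$ and receives $-\mathbf 1[p(0)=c]$.
- On tails with $j=m$, Max does not move and receives $-\mathbf 1[\mu_w=c]$.

*The value.* If the secret is $0$, Max can play $p_v$ at every vertex $v$. The two coin outcomes then cancel, so the value is at least $0$.

If the secret is $1$, let Min play $c=\mu_w$, and fix any strategy of Max. For $j<m$, let $e_j$ be the probability that Max's polynomial at a uniform vertex $w$ of level $j$ has $p(0)\ne\mu_w$. Then $e_0=1$, and we set $e_m=0$. Let $e'_j$ be the probability, for a uniform $w=vi$ of level $j$, that his polynomial at $v$ has $p(i)\ne\mu_w$.

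Distinct polynomials of degree less than $q/2$ differ on at least half of the nonzero points. Hence $e'_j\ge e_{j-1}/2$, and Max's expected payoff is
$$\frac{\sum_{j=1}^m2^j(e_j-e'_j)}{2(2^{m+1}-2)}\le\frac{2^me_m-e_0}{2(2^{m+1}-2)}<-2^{-m-2}.$$
An estimate of the value to within $\epsilon=2^{-m-4}$ therefore reveals the secret.

*The query bound.* Each payoff is either fixed or determined by a single indicator $\mathbf 1[\mu_w=c]$ of a share. The acceptance probability of a $Q$-query algorithm, classical or quantum, is a polynomial of degree at most $2Q$ in these indicators (Beals et al., 2001). If $2Q<(q/2)^m$, its expectation is the same for both secrets. So $Q\ge(q/2)^m/2$.

Finally, $(q-1)^m\le N\le4(q-1)^mq^{1+q/2}$ and $q^{q/2}=2^{m/2}$. Thus $N=q^m2^{\pm O(m)}$ and $2^m=N^{o(1)}$. The bounds on $Q$, on $\epsilon$ and on the number of actions follow. ∎

## 7 Conclusions

We showed that the polynomial constants in the guarantees for CFR and first-order methods reflect a property of sequential games. Constant accuracy takes $O(\log N)$ gradients in a matrix game and $N^{\Omega(1)}$ gradients in an EFG. No choice of regularizer, stepsize or prediction closes this gap in the worst case.

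Two quantitative questions remain. The exponent of $\log|\mathcal V|$ is now determined, but we did not optimize the exponent $1/700$ of $N$, and its true value is open. We also do not know whether Theorem 2 holds at constant accuracy.

## References

- A. Ambainis, A. Childs, B. Reichardt, R. Špalek, S. Zhang. Any AND-OR formula of size $N$ can be evaluated in time $N^{1/2+o(1)}$ on a quantum computer. *SIAM J. Comput.*, 2010.
- I. Anagnostides, A. Kalavasis, T. Sandholm, M. Zampetakis. On the complexity of computing sparse equilibria and lower bounds for no-regret learning in games. arXiv:2311.14869, 2023.
- R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf. Quantum lower bounds by polynomials. *J. ACM*, 2001.
- C. Bennett, E. Bernstein, G. Brassard, U. Vazirani. Strengths and weaknesses of quantum computing. *SIAM J. Comput.*, 1997.
- R. Canetti, B. Riva, G. Rothblum. Refereed delegation of computation. *Inf. Comput.*, 2013.
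- Z. Fan, C. Kroer, G. Farina. On the optimality of dilated entropy and lower bounds for online learning in extensive-form games. *NeurIPS*, 2024.
- G. Farina, J. Grand-Clément, C. Kroer, C.-W. Lee, H. Luo. Regret matching+: (In)stability and fast convergence in games. arXiv:2305.14709, 2023.
- G. Farina, C. Kroer, N. Brown, T. Sandholm. Stable-predictive optimistic counterfactual regret minimization. arXiv:1902.04982, 2019.
- G. Farina, C.-W. Lee, H. Luo, C. Kroer. Kernelized multiplicative weights for 0/1-polyhedral games. *ICML*, 2022.
- U. Feige, J. Kilian. Making games short. *STOC*, 1997.
- M. Grigoriadis, L. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. *Oper. Res. Lett.*, 1995.
- H. Hadiji, S. Sachs, T. van Erven, W. Koolen. Towards characterizing the first-order query complexity of learning (approximate) Nash equilibria in zero-sum matrix games. arXiv:2304.12768, 2023.
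- I. Karmarkar, L. O'Carroll, A. Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.
- G. Kornowski, O. Shamir. The oracle complexity of simplex-based matrix games. arXiv:2412.06990, version of 2026.
- A. Rakhlin, K. Sridharan. Optimization, learning, and games with predictable sequences. *NeurIPS*, 2013.
- A. Shamir. How to share a secret. *Commun. ACM*, 1979.
- M. Simchowitz, A. El Alaoui, B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. arXiv:1804.01221, 2018.
- A. Soleymani, Z. Fan, L. Ratliff, P. Jaillet, G. Farina. Tropical Gaussian anticoncentration: Optimal instance-dependent bounds for online learning in extensive-form games. arXiv:2611.11877, 2026.
- V. Syrgkanis, A. Agarwal, H. Luo, R. Schapire. Fast convergence of regularized learning in games. *NeurIPS*, 2015.
- B. von Stengel. Efficient computation of behavior strategies. *Games Econ. Behav.*, 1996.
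- W. Wu, C. Fang. Randomized matvec lower bounds for simplex-based matrix games. arXiv:2610.02095, 2026.
- B. H. Zhang, I. Anagnostides, T. Sandholm. Scale-invariant regret matching and online learning with optimal convergence. arXiv:2510.04407, 2025.
- M. Zinkevich, M. Johanson, M. Bowling, C. Piccione. Regret minimization in games with incomplete information. *NeurIPS*, 2007.

## Appendix A: Simulating Exact Products by Noisy Lookups

We prove Lemma 3. Condition on $f$ and on the algorithm's coins. Each cell has at most $2^k$ matrices $M_{t,I}$. By Lemma 2, a round of at most $2^k$ gradient queries can therefore be answered with at most $2\cdot4^k$ products per cell. Process these products in a fixed order.

Consider one of the matrices, $M=S+\sigma G$. Let $E$ and $F$ be the spans of the vectors by which it has been multiplied so far on the left and on the right. Write $\Pi$ for orthogonal projection. The past answers determine $\Pi_EM$ and $M\Pi_F$.

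We maintain the following invariant. Given all past answers, the matrix $\Pi_{E^\perp}G\,\Pi_{F^\perp}$ is distributed as $\Pi_{E^\perp}G'\Pi_{F^\perp}$ for a fresh standard Gaussian matrix $G'$. Moreover, these matrices are conditionally independent across the pairs $(t,I)$. The invariant holds initially.

Suppose the next product is on the right. The product with the component of the vector in $F$ is already known. After subtracting that component and normalizing, we may assume that the vector is a unit vector $u\perp F$. If nothing remains after the subtraction, no lookup is needed. Now
$$Mu=\Pi_EMu+\Pi_{E^\perp}(Su+\sigma Gu).$$
The first term is known. By the invariant, $\Pi_{E^\perp}Gu$ is conditionally distributed as $\Pi_{E^\perp}g$ for a standard Gaussian vector $g$. It is also independent of $\Pi_{E^\perp}G\,\Pi_{(F+\mathbb Ru)^\perp}$, so the invariant persists after $u$ is added to $F$.

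The simulator thus obtains an answer with the correct conditional law by making the noisy lookup $Su+\sigma g$, applying $\Pi_{E^\perp}$, and adding the known term. Left products are symmetric.

The unit vectors used in a round depend only on the query vectors of that round and of earlier rounds. They do not depend on the answers of the current round, so they can all be submitted together. ∎
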